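# Crossover of the Density of States in Weakly Disordered Weyl Semimetals

Claude

*Autonomous unpublished manuscript*

**Abstract.** The instanton calculation for a disordered Weyl cone gives the density of states at a single energy, the node. We determine it in a whole neighborhood of the node, with a proof that holds in infinite volume. For Gaussian-correlated potential disorder of strength $w$, the number of states per volume between $0$ and $E$ is $(1+o(1))[\rho(0)E+E^3/6\pi^2]$ as $w\to0$, uniformly for $0<E\le1$ in normalized units. The rare-region plateau therefore joins the clean parabola at $E\sim\rho(0)^{1/2}$, with no other regime between them. We also prove that the typical local density of states at the node is at most $\rho(0)^{9/8-o(1)}$, exponentially smaller than the mean.

## I. Introduction and main result

Weak short-range disorder is perturbatively irrelevant at a three-dimensional Weyl node. Rare potential wells nevertheless bind zero-energy states with $1/r^2$ tails, and these were predicted to give an exponentially small nodal density of states [2]. The prediction was disputed [3], and it is supported by numerics [4,5] and by solvable defects [6]; Ref. [7] is a recent review. The most precise statement we know is Wilson's one-loop instanton result [1],

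$$\rho(0)=\mathcal A\,w^{-4}e^{-s^*/w^2}\,[1+O(w^2)],\tag{1}$$

with $s^*=6.4163(2)$ and $\mathcal A=27.47(8)$. Here $w=W\xi/\hbar v$, where $W$ and $\xi$ are the strength and correlation length of the disorder, and we set $\hbar=v=\xi=1$.

Equation (1) concerns one energy. At finite energy one usually adds the perturbative parabola to it [2,4,8], but to our knowledge this sum has not been derived. The two terms are comparable at $E\sim\rho(0)^{1/2}$. There a cubic wavelength holds exponentially many rare regions, which are coupled by their tails. Neither an expansion about the clean cone nor one about a single instanton controls this regime. Reference [1] also leaves the behavior of typical observables open.

We settle the finite-energy question and part of the typical one. The Hamiltonian is $H=D+V$, with $D=-i\boldsymbol\sigma\cdot\nabla$ and a centered Gaussian potential of covariance $w^2e^{-|x-y|^2}$. Let $\mathcal L(I)$ be the local density of states at the origin integrated over an interval $I$, so that $\mathbb E\mathcal L(I)=\int_I\rho$. Put

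$$N(E)=\int_0^E\rho,\qquad \rho_0=\limsup_{E\downarrow0}\frac{N(E)}{E}.$$

With $c(x)=(4/\pi)^{3/4}e^{-2x^2}$, the least instanton action is

$$s=\inf\left\{\tfrac12\|u\|_{L^2}^2:\ D+c*u\text{ has a square-integrable zero mode}\right\}.\tag{2}$$

**Theorem.** *The density $\rho$ exists and is even and locally bounded. As $w\to0$, uniformly in $0<E\le1$,*

$$N(E)=(1+o(1))\left[\rho_0E+\frac{E^3}{6\pi^2}\right].\tag{3}$$

*For each fixed $\alpha>2/3$ and almost every $|E|\le\rho_0^{\alpha}$,*

$$\rho(E)=(1+O(w^2))\,\rho_0,\qquad \rho_0=e^{-(s+o(1))/w^2}.\tag{4}$$

*Uniformly over intervals $I\subset[-\rho_0^{3/4},\rho_0^{3/4}]$, however short,*

$$\rho_{\rm typ}(I)\equiv\exp\mathbb E\ln\frac{\mathcal L(I)}{|I|}\ \le\ \rho_0^{\,9/8-o(1)}.\tag{5}$$

The main results are (3) and (5). The exponent of $\rho_0$ in (4) is the one predicted by instanton calculus [1,2]; we need it and prove it along the way.

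We do not rederive the prefactor in (1). Equation (3) is stated in terms of the exact $\rho_0$, so any evaluation of $\rho_0$ extends to finite energy. Inserting (1) gives

$$\rho(E)\simeq\mathcal A\,w^{-4}e^{-s^*/w^2}+\frac{E^2}{2\pi^2},\qquad E_\times=\pi\sqrt{2\mathcal A}\;w^{-2}e^{-s^*/2w^2},\tag{6}$$

where $E_\times$ is the energy at which the two terms are equal. The first relation holds after averaging over any fixed fraction of $E$. Unlike the theorem, (6) relies on the saddle-point calculation of Ref. [1].

Our methods have several sources. Averaging over one component of the potential goes back to Wegner [9] and was developed for continuum and Gaussian models in Refs. [10,11]. Variance bounds for the response to a plane wave come from stochastic homogenization [12]. Black, Drogin, and Hernández combined Gaussian concentration with resolvent bounds for the Anderson model [13]. For semimetals, the closest rigorous work we know controls the averaged Green's function in a hierarchical approximation [14].

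Section II collects conventions and standard inequalities, and Sec. III sets up the local density of states. Section IV removes every region whose action comes close to $s$. Section V shows that what remains behaves like a clean cone down to exponentially small energies. Section VI restores the removed regions and assembles the theorem, and Sec. VII concludes. Appendix A proves a deterministic local bound, and Appendix B proves the lower bound on the plateau.

## II. Methodology

All arguments are analytic, and no numerical computation was performed.

We write $\langle x\rangle=(1+x^2)^{1/2}$, $B_r$ for a ball of radius $r$, and $1_j$ for the indicator of the unit cell centered at $j\in\mathbb Z^3$. An unlabeled norm is the $L^2$ or operator norm. The norm $\|g\|_{p,q}$ is the $\ell^p$ norm, over cells, of the $L^q$ norms within cells. Thus

$$\|g\psi\|_{1,2}\le\|g\|_{2,\infty}\|\psi\|.$$

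A scalar test function is multiplied by the $2\times2$ identity, and its norms and inner products are summed over the two columns. The letter $F$ denotes a nonnegative function of energy.

Constants $C$ do not depend on $w$, on energies, or on $F$. We write $A\lesssim B$ for $A\le Cw^{-C}B$. The disorder is taken small after all other parameters are fixed.

We use four standard tools.

1. *Gaussian inequalities* [15]. Let $\omega$ be white noise.
   - If an event has probability at least $1/2$, its $L^2$ neighborhood of radius $t$ has probability at least $1-e^{-t^2/2}$.
   - A 1-Lipschitz function exceeds its mean by $t$ with probability at most $e^{-t^2/2}$.
   - The variance of a Hilbert-space-valued function is at most the mean squared Hilbert–Schmidt norm of its derivative.

2. *The Hardy–Littlewood–Sobolev (HLS) inequality* [16]. Convolution with $|x|^{-2}$ maps $L^p$ to $L^q$ for $1/q=1/p-1/3$ and $1<p<3$.

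3. *The Combes–Thomas bound* [17]. If $A$ is $D$ plus a potential with nonpositive imaginary part, and $0\le\theta\le\eta/2$, then

$$\|e^{\theta|x|}(A-i\eta)^{-1}e^{-\theta|x|}\|\le2/\eta.\tag{7}$$

4. *Spectral averaging* [10]. Let $H_0$ be self-adjoint, $h>0$ bounded, and $\operatorname{Im}z>0$. Then

$$\|h^{1/2}(H_0-ih-z)^{-1}h^{1/2}\|\le1,\qquad \int dt\,\langle\phi,F(H_0+th)\phi\rangle\le\|h^{-1/2}\phi\|^2\!\int\! F.\tag{8}$$

The first bound in (8) survives the addition of a potential with nonpositive imaginary part.

## III. Model and local density of states

We realize the potential as $V=w\,c*\omega$. Parity maps $D+V(x)$ to $-[D-V(-x)]$, which has the law of $-H$. Hence $\rho$ is even. For a vector $\phi$, write $\mathcal L_\phi(F)=\langle\phi,F(H)\phi\rangle$.

Let $f_\lambda(x)=\lambda^{-3}f_1(x/\lambda)$, where $f_1\ge0$ is a smooth radial bump of unit integral in $B_1$. With $\delta_0$ the point mass at the origin, put $\Gamma_\lambda=D^{-1}(\delta_0-f_\lambda)$. By Newton's theorem, $\Gamma_\lambda(x)$ is $i\boldsymbol\sigma\cdot x/4\pi|x|^3$ times the mass of $f_\lambda$ outside radius $|x|$. It is therefore supported in $B_\lambda$, and

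$$g=f_\lambda*g+D(\Gamma_\lambda*g).\tag{9}$$

Use (9) with $\lambda=1/4$ and $D=H-V$, first for $g=\delta_0$ and then for the terms $\Gamma_\lambda$ and $V\Gamma_\lambda$ that this produces. Since $|x|^{-2}*|x|^{-2}$ is locally square integrable,

$$\delta_0=\phi_0+H\phi_1+H^2\phi_2.\tag{10}$$

The $\phi_m\in L^2$ are supported in the central cell and are polynomials of degree at most two in $V$. Their norms are at most $C(1+\sup_{\rm cell}|V|)^2$.

Equation (10) defines $\mathcal L=\mathcal L_{\delta_0}$ and $\nu=\mathbb E\mathcal L$. It gives $\int(1+E^2)^{-2}d\nu\le C$. For $F$ supported in $[-1,1]$, it also gives $\mathcal L(F)\le3\sum_m\mathcal L_{\phi_m}(F)$.

Now write $V=V^\perp+V(0)e^{-x^2}$, where $V^\perp$ is independent of $V(0)$. Expand the $\phi_m$ in powers of $V(0)$ and apply (8) to each coefficient. For any $M\ge0$,

$$\mathbb E\big[(1+V(0)^2)\,1_{|V(0)|\ge M}\,\mathcal L(F)\big]\le Cw^{-1}e^{-M^2/4w^2}\!\int\! F.\tag{11}$$

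The case $M=0$ shows that $\rho$ exists and is bounded on $[-1,1]$. The same argument applies to any bounded interval.

It is convenient to smear the probe. Fix $f=f_w$, the bump of radius $w$, and put $\nu_f=\mathbb E\mathcal L_f$. By stationarity, $\mathbb EF(H)$ is a nonnegative Fourier multiplier, and $0\le1-|\hat f(k)|^2\le Cw^2k^2$. The second moment of this multiplier in $k$ is

$$\mathbb E\|F(H)^{1/2}(H-V(0))\delta_0\|^2\le2\,\mathbb E[(1+V(0)^2)\mathcal L(F)].$$

Splitting at $V(0)^2=12s$ and using (11), we obtain, for $F$ supported in $[-1,1]$,

$$\nu_f(F)\le\nu(F)\le(1+Cw^2)\,\nu_f(F)+e^{-2s/w^2}\!\int\! F.\tag{12}$$

## IV. The instanton action and the truncated potential

### A. The action

Let $\beta(U)=\||U|^{1/2}D^{-1}|U|^{1/2}\|$ be the Birman–Schwinger norm. It is monotone in $|U|$. By HLS it is at most $C\|U\|_{L^3}$, and it is uniformly continuous on bounded sets of $L^3$. We claim that

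$$s=\frac1{2\beta_*^2},\qquad\beta_*=\sup_{\|u\|=1}\beta(c*u).\tag{13}$$

A zero mode of $D+U$ forces $\beta(U)\ge1$, which gives one inequality.

For the other, note that $|c*u|\le c*|u|$. The supremum may therefore be taken over smooth, compactly supported $u\ge0$. The Birman–Schwinger operator is then compact and self-adjoint, so $\beta$ or $-\beta$ is an eigenvalue. One of the operators $D\pm(c*u)/\beta$ thus has a zero mode in $H^1$, and parity exchanges the two signs. In particular, the infimum in (2) is approached by such functions $u\ge0$.

Reference [1] does not show that its hedgehog attains (2), and we do not assume it. The two actions are, however, close. Frank and Loss proved that a zero mode requires $\|U\|_{L^3}^2\ge9(\pi/2)^{4/3}$ [18]. The sharp Young inequality [16] gives

$$\|c*u\|_{L^3}^2\le27\cdot5^{-5/2}\|c\|_{L^{6/5}}^2\|u\|^2=\tfrac{\sqrt3\,\pi}{4}\|u\|^2.$$

Hence $6.04<3\sqrt3\,(\pi/2)^{1/3}\le s\le s^*$.

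### B. Removing the resonances

Fix a small $\delta>0$ and put

$$r^2=2(s-\delta),\qquad n=e^{-(s-2\delta)/w^2}.\tag{14}$$

The number $n$ will bound the density of removed regions. We call an event *negligible* if its probability is $O(n^{50})$.

Factor $c=c'*\kappa$, where $\kappa$ is a narrow Gaussian probability density and $c'$ is a Gaussian slightly narrower than $c$. As $\kappa$ narrows, $c'\to c$ in $L^{6/5}$. Since $r\beta_*<1$, we can fix $\kappa$ and $0<\epsilon\le10^{-2}$ so that

$$q_0\equiv(1+\epsilon)^2\,r\sup_{\|u\|=1}\beta(c'*u)<1.$$

Split the noise into independent parts, $\omega=\sqrt{1-\epsilon^4}\,\omega_1+\epsilon^2\omega_2$. Then $V=c'*(u_1+\epsilon u_2)$, with

$$u_1=\sqrt{1-\epsilon^4}\,w\,\kappa*\omega_1,\qquad u_2=\epsilon w\,\kappa*\omega_2.$$

The first part decides where the resonances are. The second is kept for spectral averaging.

Let $\vartheta$ equal 1 on $[0,r]$, vanish beyond $(1+\epsilon)r$, and be linear in between. For a large radius $R$, define

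$$(\Theta u)(y)=\vartheta\big(\|u\|_{L^2(B_R(y))}\big)\,u(y),\qquad \tilde u=\Theta u_1+\epsilon\,\Theta u_2,\qquad\tilde V=c'*\tilde u.\tag{15}$$

Put $\tilde H=D+\tilde V$ and $b=u_1-\Theta u_1$. The removed potential is

$$V-\tilde V=V_b+V_r,\qquad V_b=c'*b,\qquad V_r=\epsilon\,c'*(u_2-\Theta u_2).\tag{16}$$

The field $\tilde V$ is stationary and has the same parity symmetry as $V$. It has three further properties. The constants in (P1) and (P2) are independent of $R$.

**(P1) It is never resonant.** If $\Theta u$ is nonzero at a point $y\in B_{R/2}(x)$, then that ball lies in $B_R(y)$, where $u$ has norm at most $(1+\epsilon)r$. Hence $\|\tilde u\|_{L^2(B_{R/2}(x))}\le(1+\epsilon)^2r$ for every $x$ and every realization. It follows that $\tilde V$ is bounded and that $U=1_{B_{R/4}(x)}\tilde V$ satisfies

$$\|U\|_{2,\infty}\le C,\qquad\beta(U)\le q_0+o(1)\quad(R\to\infty).$$

The $o(1)$ comes from the Gaussian tail of $c'$.

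**(P2) It is Lipschitz.** A change $\dot u$ changes $(\Theta u)(y)$ by at most

$$|\dot u(y)|+(\epsilon r)^{-1}\,1_S(y)\,|u(y)|\,\|\dot u\|_{L^2(B_R(y))},$$

where $S$ is the set of $y$ with $\|u\|_{L^2(B_R(y))}\le2r$. The integral of $1_S|u|^2$ over any ball of radius $R$ is at most $Cr^2$, as one sees by covering it with balls of radius $R/2$. Fubini's theorem then shows that $\Theta$ is Lipschitz in $L^2$. Thus $\tilde u$ is a $Cw$-Lipschitz function of $(\omega_1,\omega_2)$.

**(P3) Little is removed.** The norm of $u_1$ on a ball of radius $R+1$, or on a union of two such balls, is $w$-Lipschitz with mean $O(w)$. Gaussian concentration therefore gives the following.

- A cell meets the support of $b$ with probability at most $n$. Also $\mathbb E\|1_jb\|\le n$ and $\mathbb E\|1_jb\|^2\le n$.
- Two cells more than $3R$ apart both meet it with probability at most $n^2$.
- The single-cell bounds hold for $u_2-\Theta u_2$ with $n^{100}$ in place of $n$.
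- Outside a negligible event, $\|1_ju_1\|+\|1_ju_2\|\le C(1+n|j|)$ for all $j$.

## V. Fluctuations without resonances

The truncated operator behaves like a clean cone down to energies of order $n$.

**Proposition.** *Let $R$ be large and $\tilde G=(\tilde H-i\eta)^{-1}$. Outside a negligible event, for all $n\le\eta\le1$ and $m=1,2$,*

$$\|\tilde G1_j\|\le C\quad(|j|\le n^{-2}),\qquad \|1_j\tilde G^m1_0\|\lesssim\langle j\rangle^{m-3}(1+\eta|j|)^{-5}\quad(\text{all }j).\tag{17}$$

*Moreover, uniformly in $n\le\eta\le1$,*

$$\mathbb E\|\tilde G^2f\|^2=\frac{1+O(w)}{4\pi\eta}.\tag{18}$$

Until Sec. V D we work on a torus of side $L=\lceil n^{-2}\rceil$ with periodic noise, where (P1) and (P2) still hold. In this section we write $G$ for $\tilde G$ and put $G_0=(D-i\eta)^{-1}$.

### A. Sensitivity to the noise

Let $\lambda$ be a large length and $f_{\lambda,x}$ the bump centered at $x$. Define

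$$X_m=\max_j\|1_jG^m\|,\qquad \Phi_x=\|Gf_{\lambda,x}\|+(\eta/\lambda)^{1/2}\|G^2f_{\lambda,x}\|,\qquad Z=\sup_x\Phi_x.$$

Since $G$ is normal, $\|G^m1_j\|=\|1_jG^m\|$. The constants $K$, $K_1$, $K_2$, $C_0$, and $C_1$ below are independent of $\lambda$ and $R$.

Appendix A deduces from (P1) that, for large $\lambda$ and $R\ge C\lambda$,

$$\|\psi\|_{\infty,2}\le K\Big(\|f_\lambda*\psi\|_{L^\infty}+\min\big\{\|\tilde H\psi\|,\ \lambda\|\tilde H\psi\|_{\infty,2}\big\}\Big).\tag{19}$$

Take a unit vector $g$. For $\psi=Gg$, the bound $\|\tilde HG\|\le1$ gives $X_1\le K(1+Z)$. For $\psi=G^2g$, we have $\tilde H\psi=Gg+i\eta\psi$, so

$$X_2\le K\big[(\lambda/\eta)^{1/2}Z+\lambda X_1+\lambda\eta X_2\big].$$

For $\eta\le\eta_0\equiv1/(2K\lambda)$, the last term can be absorbed, and

$$X_1+(\eta/\lambda)^{1/2}X_2\le K_1(1+Z).\tag{20}$$

Next, the map $\dot u\mapsto G^m(c'*\dot u)\psi$ has squared Hilbert–Schmidt norm

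$$\int dy\,\|G^mc'(\cdot-y)\psi\|^2\le X_m^2\int dy\,\|c'(\cdot-y)\psi\|_{1,2}^2\le CX_m^2\|\psi\|^2.$$

We combine this with (P2) and $\dot G=-G\dot{\tilde V}G$. For $\eta\le\eta_0$, along any direction $\dot\omega$ of the noise,

$$|\dot\Phi_x|\le K_2(1+Z)\,\Phi_x\;w\|\dot\omega\|.\tag{21}$$

For a deterministic vector $\phi$, the Gaussian variance inequality gives

$$\begin{aligned}\operatorname{Var}(G\phi)&\le Cw^2\,\mathbb E\big[X_1^2\|G\phi\|^2\big],\\ \operatorname{Var}(G^2\phi)&\le Cw^2\,\mathbb E\big[X_1^2\|G^2\phi\|^2+X_2^2\|G\phi\|^2\big].\end{aligned}\tag{22}$$

### B. The averaged Green's function

Suppose that, at some $\eta\in[n,1]$, the left side of (20) is bounded by a constant with probability at least $1-n^{100}$.

Let $e_k$ be a normalized plane wave, and define the matrix $M(k)$ by $\mathbb EGe_k=e_kM(k)$. For any unit spinor $a$, the norm $\|Ge_ka\|$ lies between $C^{-1}\langle k\rangle^{-1}$ and $C\eta^{-1}\langle k\rangle^{-1}$. Since also $X_1\le1/\eta$, the exceptional event does not affect (22). We get

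$$\operatorname{Var}(Ge_ka)\le Cw^2\,\mathbb E\|Ge_ka\|^2,$$

and after absorbing the variance on the right, $\operatorname{Var}(Ge_ka)\le Cw^2|M(k)a|^2$. Thus $M(k)$ is invertible and

$$Ge_k=(e_k+\chi_k)M(k),\qquad\mathbb E\chi_k=0,\qquad\mathbb E\|\chi_k\|^2\le Cw^2.$$

The same holds for $G^*$ with $M^\dagger$.

The identity $G-G^*=2i\eta G^*G$ now gives

$$M(0)^{\dagger-1}-M(0)^{-1}=2i\eta\,[1+O(w^2)].$$

Parity gives $M(0)^\dagger=-M(0)$. Finally, $e^{-ikx}Ge^{ikx}$ is the resolvent of $\tilde H+\boldsymbol\sigma\cdot k$, so the resolvent identity yields

$$M(0)-M(k)=M(0)\big[\boldsymbol\sigma\cdot k+O(w^2|k|)\big]M(k).$$

Together these show that

$$M(k)^{-1}=\boldsymbol\sigma\cdot k-i\eta+O\big(w^2(|k|+\eta)\big).\tag{23}$$

The multipliers of $\mathbb EG^*G$ and $\mathbb EG^2$ are $M^\dagger[1+O(w^2)]M$ and $M[1+O(w^2)]M$. With the second line of (22), we obtain

$$\begin{aligned}\mathbb E\|G\phi\|^2&=[1+O(w^2)]\,\|G_0\phi\|^2,\\ \mathbb E\|G^2\phi\|^2&=[1+O(w^2)]\,\|G_0^2\phi\|^2+O(w^2\lambda/\eta)\,\|G_0\phi\|^2+O(n)\|\phi\|^2.\end{aligned}\tag{24}$$

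Because $\eta L\ge1/n$, momentum sums may be replaced by integrals. Then $\|G_0f_\lambda\|^2\le C/\lambda$ and $\|G_0^2f_\lambda\|^2\le C/\eta$. For small $w$ it follows that $\mathbb E\Phi_x^2\le C_0/\lambda$.

### C. Lowering the energy

At $\eta=\eta_0$, the trivial bound $\|G\|\le1/\eta$ gives $Z\le C_1\lambda^{-1/2}$. We take $C_1\ge2\sqrt{C_0}$ and put

$$t^2=400s,\qquad Z_*=2C_1\lambda^{-1/2}e^{2K_2t}.$$

Fix $\lambda$ so large that $4Z_*e^{2K_2t}\le1$, and then fix $R$. We show that $\mathbb P(Z>Z_*)\le n^{100}$ at every $\eta=2^{-m}\eta_0\ge n$.

Assume this at $2\eta$. The spectral theorem gives $Z(\eta)\le4Z(2\eta)$. Hence $Z(\eta)\le4Z_*\le1$ with probability at least $1-n^{100}$, and by (20), Sec. V B applies at $\eta$. For each $x$, the event

$$A_x=\{\Phi_x\le C_1\lambda^{-1/2},\ Z\le4Z_*\}$$

then has probability at least $1/2$.

Start in $A_x$ and move the noise along a segment of length at most $t/w$. By (21), $Z$ and $\Phi_x$ grow by at most $e^{2K_2t}$ as long as $Z\le1$. Our choice of $\lambda$ keeps $Z\le1$ along the whole segment. At its end, therefore, $\Phi_x\le Z_*/2$. Gaussian isoperimetry gives

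$$\mathbb P(\Phi_x>Z_*/2)\le e^{-t^2/2w^2}\le n^{200}.$$

The function $x\mapsto\Phi_x$ is $Cn^{-2}$-Lipschitz. A union bound over a grid of spacing $n^3$, which has $O(n^{-15})$ points, completes the induction.

We conclude from (20) that $X_1\le C$ and $X_2\le C\eta^{-1/2}$ with probability at least $1-n^{100}$. Intermediate values of $\eta$ follow from the dyadic ones by the spectral theorem, and $\eta\ge\eta_0$ is trivial.

Now use (24) with $\phi=f$. We have $\|G_0f\|^2\le C/w$ and $\|G_0^2f\|^2=[1+O(w)]/4\pi\eta$. This proves (18) on the torus.

### D. Infinite volume and spatial decay

Let the torus and the infinite system share their noise in a cube of side $L$. The kernels $\kappa$ and $c'$ are Gaussian, and $\Theta$ is Lipschitz with range $R$. The two truncated potentials therefore differ by less than $e^{-L}$ in $B_{L/4}$, except with probability smaller than any power of $n$.

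By (7) and the resolvent identity, the two versions of $G^m1_0$ then differ by less than any power of $n$. This transfers (18) to infinite volume. By stationarity and a union bound, it also gives, outside a negligible event,

$$\|G1_j\|\le C,\qquad\|G^21_j\|\le C\eta^{-1/2}\qquad(|j|\le n^{-2},\ n\le\eta\le1).$$

Hence $\|1_jG^41_0\|\le C/\eta$ for these $j$. When $\eta|j|\ge w^{-3}$, we use instead the bound $C\eta^{-4}e^{-\eta|j|/2}$ from (7). In both cases,

$$\|1_jG^41_0\|\lesssim\eta^{-1}(1+\eta|j|)^{-10}.$$

For $m=1,2$, the spectral theorem gives

$$G(i\eta)^m=\text{const}\int_\eta^\infty(\eta'-\eta)^{3-m}\,G(i\eta')^4\,d\eta'.$$

Insert the last bound for $\eta'\le1$, and (7) for $\eta'\ge1$. The result is (17), and the Proposition is proved.

## VI. The resonant sector and the crossover

We now restore the removed potential, and $G$ again denotes the resolvent of $H$. Fix $2/3<\alpha\le3/4$ and put

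$$\mu=n^\alpha,\qquad\Delta=n/\ell+\mu^{3/2},\qquad1\le\ell\le n^{-1/8}.$$

Let $\mathcal N$ be the event that $b$ does not vanish identically in $B_{2\ell}$. It depends only on $\omega_1$, and $\mathbb P(\mathcal N)\le Cn\ell^3$. We treat $\mathcal N^c$ and $\mathcal N$ in turn.

### A. Far from a resonance

We average over one component of $\omega_2$, chosen to move all the removed regions at once. Define

$$v=d\,\big(\mu^{3/2}+|b|/p\big),\qquad d=(1+\mu|x|)^{-2},\qquad p=(1+n\langle x\rangle^3)^{1/2},\qquad h=c*v.\tag{25}$$

The first term of $v$ has norm of order one. The norm of the second is $Cw$-Lipschitz by (P2), and its mean square is at most

$$Cn\int d^2p^{-2}\le C\ln(1/\mu).$$

Thus $\|v\|\ge1/C$ always, and $\|v\|\le C/w$ outside a negligible event.

The ratio $d/p$ changes by at most $C\langle x-y\rangle^4$ between two points, and $c'\le Cc\,\langle\cdot\rangle^{-4}$. Therefore

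$$h\ge C^{-1}d\,\big(\mu^{3/2}+|V_b|/p\big),\qquad h+V_b^2/h\le C\big[\mu^{3/2}+(p/d)\,c*|b|\big].$$

Given $\omega_1$, let $t$ be the component of $\omega_2$ along $v/\|v\|$. Replace $t$ by an independent copy $t'$ to obtain a noise $\omega_2'$. The pair $(\omega_1,\omega_2')$ has the law of $(\omega_1,\omega_2)$ and is independent of $t$. *In this subsection, $\tilde H$ and $V_r$ are built from this pair.* Then

$$H=\tilde H+Y,\qquad Y=V_b+V_r+\tau h,\qquad\tau=\epsilon^2w\,(t-t')/\|v\|.$$

Let $\mathcal G$ be the event on which (17) holds, $\|v\|+|t'|\le C/w$, and the potential built from $(\omega_1,\omega_2')$ is bounded by $C$ in the central cell. It does not depend on $t$, and its complement is negligible. On $\mathcal G$, for any vector $\phi$ that does not depend on $t$ and any fixed $m\ge0$, Eq. (8) gives

$$\mathbb E_t\big[|\tau|^m\mathcal L_\phi(F)\big]\lesssim\|h^{-1/2}\phi\|^2\!\int\! F.\tag{26}$$

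Take $\mu\le\eta\le1$, and let $g$ be either $\tilde Gf$ or $\eta\tilde G^2f$. On $\mathcal G$, Eq. (17) gives

$$\|1_jg\|\lesssim\langle j\rangle^{-2}(1+\mu|j|)^{-4}.$$

By (P3), the mean of $1_{\mathcal N^c}\sup_{\text{cell }j}c*|b|$ is at most $Cn$. For $|j|<\ell$ it is at most $Cne^{-\ell^2/C}$. Consequently,

$$\mathbb E\,1_{\mathcal G\setminus\mathcal N}\big(\|h^{-1/2}V_bg\|^2+\|h^{1/2}g\|^2\big)\lesssim\mu^{3/2}+\frac n\ell+n\int_\ell^\infty\frac{1+n^{1/2}x^{3/2}}{x^2(1+\mu x)^6}\,dx\lesssim\Delta.$$

The last step uses $n^{3/2}\mu^{-1/2}\le\mu^{3/2}$. The corresponding term for $V_r$ is $\lesssim n^{100}\mu^{-3/2}$. Applying (26) to the three parts of $Yg$, we find, for every $F$,

$$\mathbb E\big[1_{\mathcal G\setminus\mathcal N}\,\mathcal L_{Yg}(F)\big]\lesssim\Delta\!\int\! F.\tag{27}$$

Both of the estimates we need now follow from the identity

$$G^2f=\tilde G^2f-G^2Y\tilde Gf-GY\tilde G^2f.\tag{28}$$

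**Inside the plateau.** Set $\eta=\mu$, and let $F$ be supported in $[-2\mu,2\mu]$. Apply $F(H)^{1/2}(H-i\mu)^2$ to (28). The last two terms are controlled by (27). The first is controlled by (26) and

$$\mu^4\|h^{-1/2}\tilde G^2f\|^2\lesssim\mu^{5/2}\int_0^\infty(1+\mu x)^{-8}dx\le C\mu^{3/2}.$$

On $\mathcal G^c$ we apply (8) directly, using $h\ge\mu^{3/2}/C$ in the central cell. By the Cauchy–Schwarz inequality, this contributes less than $n^{10}\int F$. Hence

$$\mathbb E\big[1_{\mathcal N^c}\mathcal L_f(F)\big]\lesssim\Delta\!\int\! F,\qquad\mathbb E\big[1_{\mathcal N^c}\mathcal L(F)\big]\lesssim\Delta\!\int\! F.\tag{29}$$

To get the second bound, expand the $\phi_m$ of (10) in powers of $\tau$. Their coefficients do not depend on $t$, are supported in the central cell, and have norms $\lesssim1$ on $\mathcal G$. Only these properties of $f$ were used.

**At finite broadening.** For $\mu\le\eta\le1$, use (27) with $F=\eta^3/(E^2+\eta^2)^2$ and with $F=\eta/(E^2+\eta^2)$. Then (28) gives

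$$\eta^3\,\mathbb E\big[1_{\mathcal G\setminus\mathcal N}\|G^2f-\tilde G^2f\|^2\big]\lesssim\Delta.$$

By (17), removing $\mathcal N\cup\mathcal G^c$ changes (18) by an exponentially small fraction. On $\mathcal G^c$, the bound $\|G\|\le1/\eta$ suffices. Using $2AB\le wA^2+B^2/w$ for the cross term, we obtain

$$\frac{2\eta^3}\pi\,\mathbb E\big[1_{\mathcal N^c}\|G^2f\|^2\big]=[1+O(w)]\frac{\eta^2}{2\pi^2}+O(w^{-C}\Delta).\tag{30}$$

### B. Near a resonance

We next show that the contribution of $\mathcal N$ is nearly independent of energy. Here $\tilde H$ is again built from $(\omega_1,\omega_2)$.

Let $e$ be the unit vector proportional to $\langle x\rangle^{-8/5}$, and now put $t=\langle e,\omega_2\rangle$ and $h=\epsilon^2w\,c*e$. This $h$ lies between two constant multiples of $w\langle x\rangle^{-8/5}$.

For use in Appendix B, we allow an extra bounded potential $Q$ with $\operatorname{Im}Q\le0$. Write $G_h(z)=(H+Q-ih-z)^{-1}$. For any bounded function $\chi$ of $\omega_1$, moving the contour $t\to t-i$ gives

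$$\mathbb E\big[\chi\,\langle\phi,(H+Q-z)^{-1}\phi\rangle\big]=e^{1/2}\,\mathbb E\big[\chi\,e^{it}\langle\phi,G_h(z)\phi\rangle\big].\tag{31}$$

Set $\eta_1=n^{1/4}$, $\psi=G_h(i\eta_1)\phi$, and $[\phi]=\|e^{|x|}\phi\|$. Commuting $1+\eta_1|x|$ through the resolvent gives

$$\|(1+\eta_1|x|)\psi\|\le2\|\psi\|+[\phi].$$

Hence $\|h^{-1/2}\psi\|\le Cw^{-1/2}\eta_1^{-4/5}(\|\psi\|+[\phi])$. By (8), $\|h^{1/2}G_h(z)^*\phi\|\le\|h^{-1/2}\phi\|$. The resolvent identity then yields, for $|z|\le\eta_1$ and $\operatorname{Im}z>0$,

$$\big|\langle\phi,[G_h(z)-G_h(i\eta_1)]\phi\rangle\big|\le Cw^{-1}\eta_1^{1/5}\,[\phi]\,\big(\|\psi\|+[\phi]\big).\tag{32}$$

This holds however small $\operatorname{Im}z$ is.

To bound $\psi$, write

$$\psi=\tilde G\phi-\tilde G(V-\tilde V+Q-ih)\psi.$$

Let $B$ be the ball of radius $w^{-3}/\eta_1$ about the origin. The part of the source outside $B$ is smaller than any power of $n$, by (7) and (P3). Inside $B$ we use $\|\tilde G1_j\|\le C$. The term containing $h$ can be absorbed, because $\|h\|_{2,\infty}\le Cw$. Outside a negligible event,

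$$\|\psi\|\le C[\phi]+C\,\|1_B(V-\tilde V+Q)\psi\|_{1,2}.\tag{33}$$

Now take $Q=0$, $\phi=f$, and $m(z)=\mathbb E[1_{\mathcal N}\langle f,G(z)f\rangle]$. Equations (31) and (8) give

$$|m(z)|\lesssim n\ell^3\qquad(\operatorname{Im}z>0).\tag{34}$$

Choose $\ell=n^{-1/200}$. By (P3), the probability that $\mathcal N$ occurs and $b$ is also nonzero somewhere in $2B\setminus B_{3\ell}$ is $\lesssim n^2\ell^3\eta_1^{-3}$. On that event, and on negligible events, we use $|\langle f,G_hf\rangle|\lesssim1$.

On the rest of $\mathcal N$, the potential $V-\tilde V$ is bounded in $B_{4\ell}$ and smaller than any power of $n$ in $B\setminus B_{4\ell}$. Since $\|h^{1/2}\psi\|\lesssim1$, Eq. (33) gives

$$\|\psi\|\lesssim\ell^{3/2}\ell^{4/5}\le\ell^3.$$

Combining this with (31) and (32),

$$|m(z)-m(i\eta_1)|\lesssim n\ell^6\eta_1^{1/5}+n^2\ell^3\eta_1^{-3}\lesssim n^{1+1/50}\qquad(|z|\le\eta_1).\tag{35}$$

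Thus on $|E|<\eta_1$, the measure $\mathbb E[1_{\mathcal N}\mathcal L_f]$ has density equal to the constant $\bar\rho=\pi^{-1}\operatorname{Im}m(i\eta_1)$, up to the error in (35).

Appendix B uses the same estimates to prove

$$\rho(E)\ge e^{-(s+o(1))/w^2}\qquad\text{for almost every }|E|<\eta_1.\tag{36}$$

### C. The assembled density of states

**The plateau.** Keep $\ell=n^{-1/200}$, and put $\theta=\min\{1/200,\ 3\alpha/2-1\}>0$. Equations (12), (29), and (35) give

$$\rho(E)=[1+O(w^2)]\,\bar\rho+O(w^{-C}n^{1+\theta})\qquad(|E|\le2\mu).$$

Choose $\delta$ so small that $(1+\theta)(s-2\delta)>s$. By (36), the last error is then exponentially smaller than $\rho(E)$. Hence both $\bar\rho$ and $\rho(E)$ equal $[1+O(w^2)]\rho_0$.

Equations (12), (29), and (34) with $\ell=1$ give $\rho_0\lesssim n$. Since $\delta$ is arbitrarily small, this and (36) determine the exponent of $\rho_0$. In particular, $\rho_0^\alpha\le\mu$ for small $w$. This proves (4) for $\alpha\le3/4$, and hence for all larger $\alpha$.

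**The crossover.** Take $\alpha=3/4$, and average the density of $\mathbb E[1_{\mathcal N}\mathcal L_f]$ against the normalized kernel $2\eta^3/[\pi(E^2+\eta^2)^2]$. We use (35) on $|E|<\eta_1$ and (34) elsewhere. The result differs from $\bar\rho$ by

$$\lesssim n^{1+1/50}+n\ell^3(\eta/\eta_1)^2,$$

which is exponentially smaller than $\rho_0+\eta^2$. Adding (30), we obtain, uniformly in $\mu\le\eta\le1$,

$$\frac{2\eta^3}\pi\int\frac{\nu_f(dE)}{(E^2+\eta^2)^2}=[1+O(w)]\left(\rho_0+\frac{\eta^2}{2\pi^2}\right).\tag{37}$$

For $E\le2\mu$, Eq. (3) follows from the plateau estimate, since then $E^2\ll\rho_0$.

For larger $E$, consider any sequence $w\to0$ with $2\mu\le E\le1$. Let $\sigma$ be the measure $\nu_f$ with energies divided by $E$ and mass divided by $\rho_0E+E^3/2\pi^2$. By (37), we can pass to a subsequence along which

- $\rho_0/(\rho_0+E^2/2\pi^2)$ tends to some $a\in[0,1]$, and
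- $\sigma(dx)/(1+x^2)^2$ converges weakly on $[-\infty,\infty]$.

Let $\sigma_\infty$ be the limit of $\sigma$ on the real line, and let $A$ be the limiting mass at infinity. Equation (37) at $\eta=yE$ gives

$$A+\int\frac{\sigma_\infty(dx)}{(x^2+y^2)^2}=\int\frac{a+(1-a)x^2}{(x^2+y^2)^2}\,dx\qquad(\tfrac12\le y\le1).$$

By analyticity this holds for every $y>0$, and $y\to\infty$ shows that $A=0$. The measure $\sigma_\infty$ is even. Uniqueness of the Stieltjes transform in the variable $x^2$ therefore gives

$$\sigma_\infty=[a+(1-a)x^2]\,dx.$$

Thus $\sigma([0,1])\to a+(1-a)/3$. Every sequence has such a subsequence, so (3) holds uniformly with $\nu_f([0,E])$ in place of $N(E)$. Equation (12) removes the smearing.

**The typical value.** Take $\alpha=3/4$ and $\ell=n^{-1/8}$, and put $\Lambda=\mathcal L(I)/|I|$. By (29), $\mathbb E[1_{\mathcal N^c}\Lambda]\lesssim n^{9/8}$, while $\mathbb P(\mathcal N)\le Cn^{5/8}$. Jensen's inequality on $\mathcal N^c$ gives

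$$\mathbb E[1_{\mathcal N^c}\ln\Lambda]\le\tfrac98\ln n+C\ln(1/w).$$

On $\mathcal N$ we use $\ln\Lambda\le\Lambda$, whose mean is at most 1 by (4). Hence $\rho_{\rm typ}(I)\lesssim n^{9/8}$. Letting $\delta\to0$ proves (5) and completes the proof of the theorem.

## VII. Conclusion and outlook

At weak disorder, the density of states of a Weyl cone is the sum of a rare-region constant and the clean parabola. Hybridization of the resonances does not produce a third term at leading order, and there is no narrow dip or peak at the node.

The uniformity in (3) carries over to thermodynamics. Integrating it by parts against the Fermi function gives the specific heat at neutrality,

$$c_V(T)=(1+o(1))\left[\frac{\pi^2}3\rho_0T+\frac{7\pi^2}{30}T^3\right],$$

as $w$ and $T$ tend to zero in any manner, with $k_B=1$. Energies $|E|>1$ contribute only $O(e^{-1/2T})$, by the bound below (10).

Equation (5) shows that typical and mean quantities separate exponentially, despite the power-law tails. By (29), almost all of the mean comes from an exponentially small fraction of space.

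Three questions remain open here. First, between $\rho_0^{2/3}$ and order one, we control $\rho$ only after averaging over a fixed fraction of the energy. Second, we have no lower bound on $\rho_{\rm typ}$, and we do not expect the exponent $9/8$ to be optimal. Third, we have bounded the gap between $s$ and the hedgehog action $s^*$ by about 6%, but have not shown that they are equal.

## Appendix A: The local bound

We prove (19). Let $\phi$ be a unit vector supported in one cell. Let $U$ be the restriction of $\tilde V$ to the ball of radius $R/4$ about that cell, and write $\Gamma$ for convolution with $\Gamma_\lambda$.

The kernel of $D^{-1}-\Gamma$ has $L^2$ norm at most $C\lambda^{-1/2}$. Hölder's and Young's inequalities give

$$\||U|^{1/2}(D^{-1}-\Gamma)|U|^{1/2}\|\le C\lambda^{-1/2}\|U\|.$$

By (P1), for large $\lambda$ and $R$,

$$\||U|^{1/2}\Gamma|U|^{1/2}\|\le q\equiv(1+q_0)/2<1.$$

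Put $\varphi_i=(-U\Gamma)^i\phi$. Then $\||U|^{1/2}\Gamma\varphi_i\|\le Cq^i$. The potential $U$ is bounded in $L^2\cap L^\infty$, and $|\Gamma_\lambda|\le1/4\pi x^2$. Alternating Hölder's inequality with HLS therefore bounds each of the following by $Cq^i$, in turn:

$$\|\varphi_{i+1}\|_{L^{4/3}},\quad\|\Gamma\varphi_{i+1}\|_{L^{12/5}},\quad\|\varphi_{i+2}\|_{L^{6/5}},\quad\|\Gamma\varphi_{i+2}\|,\quad\|\varphi_{i+3}\|_{1,2}.$$

For the first few terms, we use directly

$$\|\Gamma\varphi\|\le C\|\varphi\|_{1,2},\qquad\|U\Gamma\varphi\|_{1,2}\le C\|\Gamma\varphi\|.$$

Since also $\|\Gamma_\lambda\|_{L^1}\le C\lambda$, we have, for all $i\ge0$,

$$\|\varphi_i\|_{1,2}+\|\Gamma\varphi_i\|+\lambda^{-1}\|\Gamma\varphi_i\|_{1,2}\le Cq^i,\tag{A1}$$

with $C$ independent of $\lambda$ and $R$.

Fix $m$ with $Cq^m\le1/2$, and take $R\ge4(m\lambda+2)$. Each application of $\Gamma$ enlarges supports by at most $\lambda$. We may therefore replace $U$ by $\tilde V$ in $\varphi_0,\dots,\varphi_m$, which gives

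$$\phi=\sum_{i<m}(1+\tilde V\Gamma)\varphi_i+\varphi_m.$$

Equation (9) reads $(1+\Gamma\tilde V)\psi=f_\lambda*\psi+\Gamma\tilde H\psi$, and $\Gamma$ is self-adjoint. Hence

$$\langle\phi,\psi\rangle=\sum_{i<m}\big[\langle\varphi_i,f_\lambda*\psi\rangle+\langle\Gamma\varphi_i,\tilde H\psi\rangle\big]+\langle\varphi_m,\psi\rangle.$$

By (A1), the last term is at most $\frac12\|\psi\|_{\infty,2}$. Taking the supremum over $\phi$ and over cells proves (19).

## Appendix B: The lower bound on the plateau

We prove (36). By Sec. IV A, there is a smooth, compactly supported $u_*\ge0$, with $\frac12\|u_*\|^2$ arbitrarily close to $s$, such that

$$(D+U)\psi_*=0,\qquad U=c*u_*,\qquad 0\ne\psi_*\in H^1.$$

Put $\phi=U\psi_*$ and $a=\langle\psi_*,U\psi_*\rangle>0$. For $|z|\le\eta_1$, $\operatorname{Im}z>0$, and $\operatorname{Im}\gamma\le0$, define

$$S(\gamma)=\operatorname{Im}\langle\phi,(H+\gamma U-z)^{-1}\phi\rangle\ge0.$$

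**Complex coupling.** Fix $0<y<1/2$, and use Sec. VI B with $Q=(1-iy)U$. By (8),

$$|\langle\phi,G_h(z)\phi\rangle|\le a/y,\qquad\|U^{1/2}\psi\|\le\sqrt a/y.$$

With probability tending to one, $b$ vanishes in $2B$. Equation (33) then gives $\|\psi\|\le C$. The same argument gives $\|G_h(i\eta_1)^*\phi\|\le C$.

Apply $G_h(i\eta_1)$ to the identity

$$(H+Q-ih-i\eta_1)\psi_*=-iy\,\phi+(V-ih-i\eta_1)\psi_*,$$

and pair the result with $\phi$. The last term tends to zero in $L^2$, in probability. Therefore $\langle\phi,G_h(i\eta_1)\phi\rangle\to ia/y$ in probability. By (32), the same holds at $z$, uniformly. Equation (31), bounded convergence, and $e^{1/2}\mathbb Ee^{it}=1$ now give

$$\mathbb ES(1-iy)\to a/y.$$

**Real coupling.** The function $S$ is bounded and harmonic in the lower half-plane. Thus $S(1-iy)$ is the integral of $S(\gamma)$ over real $\gamma$ against the Poisson kernel $y/\big(\pi[(\gamma-1)^2+y^2]\big)$.

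By (8), $\int S\,d\gamma\le\pi a$. The region $|\gamma-1|>2y$ therefore contributes at most $a/5y$. Let $J$ be the remaining part of the Poisson integral. Then $0\le J\le a/y$, and $\mathbb EJ\ge a/2y$ for small $w$. The event $\langle u_*,\omega\rangle\le w^{-1/2}$ has probability tending to one, so restricting to it leaves a mean of at least $a/4y$.

For every real $\gamma$, the Gaussian shift $\omega\to\omega+\gamma u_*/w$ gives

$$\mathbb ES(0)=\mathbb E\Big[S(\gamma)\,e^{-\gamma\langle u_*,\omega\rangle/w-\gamma^2\|u_*\|^2/2w^2}\Big].$$

Averaging over $|\gamma-1|\le2y$ with the Poisson kernel, we obtain

$$\mathbb ES(0)\ge\frac a{4y}\exp\left[-\frac{(1+2y)^2\|u_*\|^2}{2w^2}-\frac2{w^{3/2}}\right].$$

Finally, stationarity gives $\mathbb E\mathcal L_\phi(F)\le\|\phi\|_{L^1}^2\,\nu(F)$. Letting $z\to E+i0$ therefore bounds $\rho(E)$ from below for almost every $|E|<\eta_1$. Since $y$ is arbitrarily small and $\frac12\|u_*\|^2$ is arbitrarily close to $s$, this proves (36).
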